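\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\f}{\mathsf f}
\newcommand{\m}{\mathsf m}
\newcommand{\WW}{\circ}
\newcommand{\BB}{\bullet}
\newcommand{\wind}{\operatorname{wind}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{rem}[prop]{Remark}

\title{The speed of growth for dimer dynamics\\ on arbitrary periodic graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\sloppy

\begin{abstract}
Chhita and Ferrari computed the stationary speed of the Borodin--Ferrari growth model on the honeycomb graph. We extend the model and the formula to every periodic planar bipartite graph with arbitrary periodic weights. To each holomorphic function $\varphi$ on $(\mathbb C^*)^2$ with real coefficients we associate an explicit Markov dynamics on dimer coverings. It is well defined and stationary in every liquid and gaseous phase. Its speed is $\pi^{-1}\Im\varphi$, evaluated at the point of the spectral curve that represents a liquid phase, and zero in a gaseous phase. The Borodin--Ferrari model is the case of the honeycomb graph and one monomial.
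\end{abstract}

\section{Introduction}
This paper concerns irreversible dynamics on dimer coverings, viewed through the height function as growth models in $2+1$ dimensions. The basic example is the interlacing particle system of Borodin and Ferrari~\cite{BF}, which lives on the honeycomb graph and belongs to the \emph{anisotropic KPZ class}. Toninelli~\cite{Ton} constructed it on the whole plane and showed that the dimer Gibbs measures are stationary. He also introduced an analogue on the square lattice.

The \emph{speed of growth} in a stationary state is given by an infinite series of probabilities. Chhita and Ferrari~\cite{CF} summed this series for the honeycomb graph. They found a single entry of the inverse Kasteleyn matrix, equal to
\begin{equation}\label{CF}
v=\frac1\pi\,\frac{\sin\theta_b\,\sin\theta_c}{\sin\theta_a},
\end{equation}
where $\theta_a/\pi,\theta_b/\pi,\theta_c/\pi$ are the densities of the three lozenges. Chhita, Ferrari and Toninelli~\cite{CFT} then treated the square lattice. Both results concern uniform weights and rely on an interlacing structure special to these two graphs. For periodic weights on the square lattice, Chhita and Toninelli~\cite{CT1,CT2} determined the speed of domino shuffling, a discrete time evolution under which the weights in general change. For a general dimer model, Borodin and Toninelli~\cite{BT} showed that a hydrodynamic equation preserves limit shapes exactly when its speed is harmonic on the spectral curve. Their theorem is macroscopic and does not produce a dynamics.

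We remove the restrictions on the graph and on the weights. For every periodic dimer model we construct continuous time dynamics, with rates independent of the slope, which preserve all liquid and gaseous Gibbs measures. We compute their speed in Theorem~\ref{main}. The result of~\cite{CF} is a special case (Proposition~\ref{honey}). Locally, every harmonic function is matched to any prescribed order by one of these speeds (Corollary~\ref{akpz}). On general graphs the dynamics both deposit and remove material. We do not claim that they are monotone, or that they exhaust the dynamics with Gibbs stationary states.

The idea taken from~\cite{CF} is to expand an entry of the inverse Kasteleyn matrix at two non-adjacent vertices into probabilities of local events. Their expansion follows a column of particles. Ours follows shortest augmenting paths, which exist on any graph (Proposition~\ref{identity}). Interlacing is replaced by two sign-reversing involutions on coverings with two holes. Moving holes is familiar from worm and event-chain algorithms~\cite{SM,BKW}, and augmenting paths and lattice translations were used to compare matchings with and without holes in~\cite{JS,KRS}.

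\section{Model and results}

\subsection{Periodic dimer models}
Let $G$ be a connected simple bipartite graph embedded in the plane, locally finite and with bounded faces. The graph, its colouring and its positive edge weights are $\Z^2$-periodic. We assume that each edge belongs to some $\Z^2$-periodic dimer covering; any other edge is never occupied in a translation invariant state. Let $\Omega$ be the set of dimer coverings, and let $K(w,b)$ be a real periodic Kasteleyn matrix. We write $K(e)=K(w,b)$ for an edge $e=(w,b)$.

Orient the edges from white to black and regard sets of edges as flows. For a dual path $\lambda$, let $\langle c,\lambda\rangle$ be the flux of the flow $c$ through $\lambda$, from right to left. If $\sigma,\sigma'\in\Omega$ differ at finitely many edges, then $\sigma'-\sigma$ is a cycle. Passing from $\sigma$ to $\sigma'$ raises the height at a face $\f$ by the winding number $\wind_\f(\sigma'-\sigma)$.

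Fix a fundamental cell, and let $x(u)\in\Z^2$ be the cell of the vertex $u$. For a periodic flow $c$ put
\[
\hom(c)=\sum_{e=(w,b)\bmod\Z^2}c(e)\,(x(b)-x(w)).
\]
Let $\lambda_\tau$ be a dual path from a face $\f$ to $\f+\tau$, where $\tau\in\Z^2$, and write $\tau\wedge\rho=\tau_1\rho_2-\tau_2\rho_1$. If $c$ is periodic and divergence free, then
\begin{equation}\label{flux}
\langle c,\lambda_\tau\rangle=\tau\wedge\hom(c).
\end{equation}

For $w,b$ in the fundamental cell, set $K(z)_{w,b}=\sum_{x\in\Z^2}K(w,b+x)z^x$, where $z^x=z_1^{x_1}z_2^{x_2}$. Let $P(z)=\det K(z)$. Its Newton polygon $N$ is the convex hull of the classes $\hom(\sigma)$ of periodic coverings. We assume that its interior $N^\circ$ is not empty. The \emph{amoeba} is the set of $B\in\R^2$ for which $P$ has a zero on $\T_B=\{|z_1|=e^{B_1},|z_2|=e^{B_2}\}$. With $dz$ the normalized Haar measure, define
\begin{equation}\label{kernel}
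K^{-1}(b+x,w+y)=\int_{\T_B}K(z)^{-1}_{b,w}\,z^{x-y}\,dz .
\end{equation}
For a kernel $H$ and a list $S$ of pairs $(w_i,b_i)$, write $H[S]=\det[H(b_i,w_j)]_{i,j}$. For a set $S$ of edges, write $K^S=\prod_{e\in S}K(e)$.

We use the following results from \cite[Sections 4 and 5]{KOS}, \cite[Chapter 9]{She} and \cite{KO}.

\begin{thm}[Kenyon, Okounkov, Sheffield]\label{KOS}
Let $B$ lie in the interior of the amoeba (liquid phase) or in a bounded component of its complement (gaseous phase).
\begin{enumerate}
\item[(a)] In a liquid phase, $P$ has on $\T_B$ either one real zero $\zeta$, which is an isolated node, or two conjugate zeros $\zeta,\bar\zeta$. In the second case they can be labelled so that $\Im(z_1\partial_1P/z_2\partial_2P)>0$ at $\zeta$. On the boundary of the amoeba the zeros are real.
\item[(b)] The integral \eqref{kernel} converges, and $|K^{-1}(b,w)|\le Ce^{B\cdot(b-w)}/(1+|b-w|)$. The formula $\mu(S\subset\sigma)=K^SK^{-1}[S]$ defines a translation invariant Gibbs measure $\mu$ on $\Omega$ with trivial tail.
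\item[(c)] The slope $\rho=\hom(e\mapsto\mu(e\in\sigma))$ lies in $N^\circ$, and every ergodic Gibbs measure with slope in $N^\circ$ arises in this way. The case of two zeros corresponds to $\rho\notin\Z^2$. There $B$ and $\zeta$ are real analytic functions of $\rho$, and $(\arg\zeta_1,\arg\zeta_2)\equiv\pi(\rho_2,-\rho_1)$ modulo $\pi$.
\end{enumerate}
\end{thm}

\subsection{The dynamics}
For a white vertex $w$ and a black vertex $b$, let $\Omega_{w,b}$ be the set of matchings that cover every vertex except the two \emph{holes} $w,b$ and differ from some dimer covering at finitely many edges. Each $\xi\in\Omega_{w,b}$ has an \emph{augmenting path}, that is, a simple path from $w$ to $b$ whose even-numbered edges belong to $\xi$. Let $\gamma(\xi)$ be the shortest one, with ties broken by a fixed translation invariant order, and let $\ell(\xi)$ be its length. The dimer covering
\[
\bar\xi=\xi\,\triangle\,\gamma(\xi)
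\]
is the \emph{closure} of $\xi$.

A covering, with or without holes, defines a bijection $\pi_\xi$ from white to black vertices, where the white hole is sent to the black one. If $\xi,\xi'$ differ at finitely many edges, put
\[
[\xi':\xi]=\operatorname{sgn}(\pi_\xi^{-1}\pi_{\xi'})\,K^{\xi'\setminus\xi}\big/K^{\xi\setminus\xi'} .
\]
Then $[\xi'':\xi'][\xi':\xi]=[\xi'':\xi]$. By Kasteleyn's theorem, for $\sigma,\sigma'\in\Omega$ the number $[\sigma':\sigma]$ is positive and is the ratio of the Gibbs weights.

Now fix
\[
\varphi(z)=\sum_{\tau\in\Z^2}a_\tau z^\tau,\qquad a_\tau\in\R,\qquad \sum_\tau|a_\tau|e^{M|\tau|}<\infty\ \text{ for all }M.
\]
A \emph{state} is a triple $s=(\tau,e,\xi)$, where $\tau\ne0$, $a_\tau\neq0$, $e=(w,b)$ is an edge and $\xi\in\Omega_{w-\tau,b}$. Its closure is $\bar s=\bar\xi$, and its signed weight is
\[
r(s)=a_\tau K(e)\,[\xi:\bar\xi].
\]
There are two ways of turning $s$ into another state $s'=(\tau,e',\xi')$.
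\begin{itemize}
\item \emph{White pivot.} The vertex $w$ is covered by an edge $e'$ of $\xi$. Replace $e'$ by $e$.
\item \emph{Black pivot.} The vertex $b-\tau$ is covered by an edge $e'-\tau$ of $\xi$. Replace $e'-\tau$ by $e-\tau$.
\end{itemize}
Each pivot is an involution and changes $\pi_\xi$ by a transposition. Hence
\begin{equation}\label{pivot}
K(e')\,[\xi':\xi]=-K(e),
\end{equation}
and $r(s')$ and $r(s)$ have opposite signs. Let $\Phi$ act by the white pivot if $r(s)>0$ and by the black pivot if $r(s)<0$. It is a permutation of the states. The dynamics has generator
\begin{equation}\label{gen}
L_\varphi F(\sigma)=\sum_{s:\,\bar s=\sigma}|r(s)|\,\big(F(\overline{\Phi s})-F(\sigma)\big).
\end{equation}
In words: open two holes, pivot once, and close the holes again.

A transition is described by a \emph{move} $\m=(\tau,e,\gamma(\xi),e',\gamma(\xi'))$, which we say is located at $e$. Its \emph{size} is $|\m|=\ell(\xi)+\ell(\xi')$, and its rate $r_\m=|r(s)|$ depends only on $\m$. The move is \emph{enabled} in $\sigma$ if it arises from a state with closure $\sigma$. This condition and the effect of the move involve only the edges in a disc $D(\m)$ of radius $C|\m|$ around $e$.

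Give each move an independent Poisson clock of rate $r_\m$. A \emph{stationary solution} is a right-continuous process $(\sigma_t)_{t\ge0}$, adapted to a filtration in which the clocks are Poisson processes, with the following properties. Each $\sigma_t$ has law $\mu$. Each edge changes finitely often in bounded time. The changes are exactly those made by the moves that are enabled when their clocks ring. Let $J_\f(t)$ be the total change of the height at $\f$ up to time $t$.

\subsection{The speed of growth}
\begin{thm}\label{main}
Let $G$ and $\varphi$ be as above, and let $\mu$ be any liquid or gaseous phase.
\begin{enumerate}
\item[(i)] A stationary solution exists and is pathwise unique. It is a Markov process and a function of $\sigma_0$ and the clocks.
\item[(ii)] For every face $\f$, we have $\mathbb E J_\f(t)=vt$ and $J_\f(t)/t\to v$ almost surely, where
\begin{equation}\label{speed}
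v=\sum_\tau a_\tau\!\sum_{e=(w,b)}\!\langle e,\lambda_\tau\rangle K(e)K^{-1}(b,w-\tau)=
\begin{cases}\dfrac1\pi\Im\varphi(\zeta)&\text{if $\mu$ is liquid},\\[2mm]0&\text{if $\mu$ is gaseous}.\end{cases}
\end{equation}
\end{enumerate}
\end{thm}

For $\varphi=z^\tau$, Theorem~\ref{KOS}(c) turns this into
\[
v=\pm\frac1\pi\,e^{\tau\cdot B}\sin(\pi\,\tau\wedge\rho),\qquad\rho\in N^\circ .
\]
The sign does not depend on $\rho$, since $N^\circ\setminus\Z^2$ is connected.

\begin{prop}\label{honey}
On the honeycomb graph with unit weights, in the coordinates of~\cite{CF}, the choice $\varphi=-z_2/z_1$ gives exactly the Borodin--Ferrari dynamics, and \eqref{speed} becomes \eqref{CF}.
\end{prop}

\begin{rem}
On the square lattice with unit weights, a coordinate function $\varphi$, taken with the appropriate sign, gives the speed found in~\cite{CFT}. Here we compare only the speeds, not the dynamics. The proof of Theorem~\ref{main} applies without change to the partially asymmetric generator $pL_\varphi+qL_{-\varphi}$, whose speed is $(p-q)v$.
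\end{rem}

\begin{cor}\label{akpz}
Regard $v$ as a function of $\rho\in N^\circ\setminus\Z^2$.
\begin{enumerate}
\item[(i)] Unless $v\equiv0$, the Hessian of $v$ has signature $(+,-)$ outside a discrete set.
\item[(ii)] Let $v_0$ be defined near a slope $\rho_0\in N^\circ\setminus\Z^2$ and harmonic as a function of $\zeta$. For every $k$ there is a polynomial $\varphi$ whose speed agrees with $v_0$ to order $k$ at $\rho_0$.
\end{enumerate}
\end{cor}

The inequality $\det D^2v\le0$ for harmonic speeds is due to~\cite{BT}. Part (ii) shows that their harmonicity condition is the only restriction on the Taylor coefficients of the speed.

\section{Proof of theorems}
The measure $\mu$ is fixed throughout. Constants may depend on $G$, $\mu$ and $\varphi$. We write $D_R$ for a disc of radius $R$.

\subsection{Augmenting paths are short}
The average $p_0$ of all periodic coverings is positive on every edge. Since $\rho\in N^\circ$, a convex combination $p$ of $p_0$ and of periodic coverings, giving positive weight to $p_0$, has $\hom(p)=\rho$. The values of $p$ around each vertex sum to one. As $G$ is connected, $\delta\le p(e)\le1-\delta$ for some $\delta>0$ and all $e$.

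Define height differences by $h(\f)-h(\f')=\langle\sigma-p,\lambda\rangle$, where $\lambda$ is a dual path from $\f$ to $\f'$. The function $h$ is Lipschitz. By \eqref{flux}, the expectations of its differences are bounded.

\begin{lem}\label{flat}
Fix $\epsilon>0$. Let $A_n$ be the event that $|h(\f)-h(\f')|\ge\epsilon n$ for two faces of a given disc $D_n$. Then $\mu(A_n)\le Ce^{-cn^2/\log n}$ for $n\ge2$.
\end{lem}

\begin{proof}
By a union bound we may fix $\f$ and $\f'$. Let
\[
X=\frac1n\sum_{x\in\Z^2,\ |x|\le\epsilon'n}\big(h(\f+x)-h(\f'+x)\big).
\]
If $\epsilon'$ is small, then $|h(\f)-h(\f')|\ge\epsilon n$ implies $|X|\ge cn^2$. Also $\mu(X)=O(n)$.

Join $\f$ to $\f'$ by a dual path of length $O(n)$ and use its translates. This gives $X=\text{const}+\sum_e\alpha_e1_{e\in\sigma}$, with bounded coefficients supported in $D_{Cn}$. For $|t|\le1$,
\[
\mu\big(e^{t\sum_e\alpha_e1_{e\in\sigma}}\big)=\det(I+A),\qquad A(e,e')=(e^{t\alpha_e}-1)K(e)K^{-1}(b_e,w_{e'}).
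\]
After conjugation by a diagonal matrix, Theorem~\ref{KOS}(b) gives $|A(e,e')|\le C|t|/(1+|e-e'|)$. Thus $\|A\|_{\rm HS}^2\le Ct^2n^2\log n$. Moreover $\operatorname{tr}A=t\sum_e\alpha_e\mu(e\in\sigma)+O(t^2n^2)$. Carleman's inequality $|\det(I+A)|\le\exp(\operatorname{tr}A+\frac12\|A\|_{\rm HS}^2)$ now yields
\[
\mu\big(e^{t(X-\mu(X))}\big)\le e^{Ct^2n^2\log n}.
\]
Apply Markov's inequality with $t=\pm c'/\log n$.
\end{proof}

Given a covering $\xi$, with or without holes, direct its dimers from black to white and all other edges from white to black. The flow $p-\xi$ follows these directions, with strength in $[\delta,1]$ on every edge. It is divergence free, apart from a unit source at the white hole and a unit sink at the black hole. Augmenting paths are the simple directed paths from the source to the sink.

\begin{lem}\label{short}
There are $\epsilon,C_0>0$ with the following property. If $\xi\in\Omega_{w,b}$ and $n=\ell(\xi)\ge C_0(1+|w-b|)$, then $\bar\xi\in A_n$ for the disc centred at $w$.
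\end{lem}

\begin{proof}
Let $S_k$ be the set of vertices reachable from $w$ in at most $k$ directed steps. For $k<n$ the net flow out of $S_k$ is positive. Hence at least a fraction $\delta/2$ of its boundary edges point outwards. The isoperimetric inequality in $G$ gives $|S_{k+1}|\ge|S_k|+c|S_k|^{1/2}$, so $|S_k|\ge c'k^2$. In the same way, the set $S'$ of vertices from which $b$ is reachable in at most $n/3$ steps has at least $c''n^2$ elements. It is disjoint from $S_k$ for $k\le n/3$.

Let $R=\kappa n$, where $\kappa$ is a small constant, and centre all discs at $w$. Take $C_0$ large in terms of $\kappa$, so that $b\in D_{R/2}$. Comparing volumes shows that neither $S'$ nor any $S_k$ with $k\ge n/6$ is contained in $D_R$. By the pigeonhole principle, some $k\in[n/6,n/3]$ satisfies
\begin{equation}\label{front}
|(S_{k+1}\setminus S_k)\cap D_{2R}|\le C\kappa^2n .
\end{equation}

Let $U$ be the component of $G\setminus S_k$ containing $b$, so that $S'\subset U$. Both $U$ and its complement are connected. The edges between them, all of which have an endpoint in $S_k$, are therefore dual to a simple closed curve $\Gamma$. This curve separates $w$ from $b$, so it meets $D_{R/2}$. It surrounds either $S_k$ or $S'$, so it leaves $D_R$.

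Thus $\Gamma$ has an arc inside $D_R$ that crosses at least $c\kappa n$ edges. By \eqref{front}, at most $C\kappa^2n$ of them point out of $S_k$. The flux of $p-\xi$ into $S_k$ through the arc is then at least $c\delta\kappa n-C\kappa^2n$. This is at least $2\epsilon n$, for some $\epsilon>0$, if $\kappa$ is small.

Finally, $\gamma(\xi)$ is a shortest directed path, so it crosses the boundary of $S_k$ exactly once. Replacing $\xi$ by $\bar\xi$ changes the flux by at most one.
\end{proof}

\begin{lem}\label{conn}
For all $w,b$ there is a simple path from $w$ to $b$ whose odd-numbered edges are simultaneously occupied with positive probability.
\end{lem}

\begin{proof}
Sample $\sigma$ from $\mu$. The set of vertices reachable from $b$ has no outgoing edge. If it is not all of $G$, follow its boundary while keeping it on the left. Along the resulting dual walk, $h$ changes monotonically by at least $\delta$ per step. By Lemma~\ref{flat} and the Borel--Cantelli lemma, this has probability zero. So almost surely there is a directed path from $b$ to $w$. Such a path is alternating, and it begins and ends with a dimer. There are only countably many paths.
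\end{proof}

\subsection{An identity for the inverse Kasteleyn matrix}
Define a signed measure on $\Omega_{w,b}$ by
\begin{equation}\label{nu}
\int F\,d\nu_{w,b}=\int\sum_{\xi\in\Omega_{w,b}:\ \bar\xi=\sigma}[\xi:\sigma]\,F(\xi)\;\mu(d\sigma).
\end{equation}
At most $C^n$ paths of length $n$ start at $w$, and each contributes a weight of modulus at most $C^n$. The bound of Lemma~\ref{flat} decays faster than any exponential. Together with Lemma~\ref{short}, it gives, for every $M$,
\begin{equation}\label{tail}
\int e^{M\ell(\xi)}\,d|\nu_{w,b}|\le C_Me^{C_M|w-b|}.
\end{equation}

Let $\nu$ be the sum of $\mu$ and all the $\nu_{w,b}$, on the disjoint union of their spaces, and set $\bar\sigma=\sigma$ for $\sigma\in\Omega$. Let $\Delta$ be a finite set of edges. Let $A$ be a measurable subset of one of these spaces that $\xi\mapsto\xi\triangle\Delta$ maps into one of them. Then
\begin{equation}\label{quasi}
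\nu(A\triangle\Delta)=\int_A[\xi\triangle\Delta:\xi]\,d\nu .
\end{equation}
To see this, split $A$ into countably many pieces on which $\xi\cap\Delta$ and the closing paths of $\xi$ and of $\xi\triangle\Delta$ are constant. On each piece the two closures differ by a fixed finite modification. The claim then follows from the Gibbs property of $\mu$ and the multiplicativity of $[\,\cdot:\cdot\,]$.

\begin{prop}\label{identity}
For all $w,b$ and every finite matching $S$ avoiding $w$ and $b$,
\[
\nu_{w,b}(S\subset\xi)=K^S\,K^{-1}[S,(w,b)].
\]
In particular, $K^{-1}(b,w)=\nu_{w,b}(\Omega_{w,b})$.
\end{prop}

By \eqref{nu}, every entry of $K^{-1}$ is thus an absolutely convergent weighted sum of probabilities of local events.

\begin{proof}
Put $H(b,w)=\nu_{w,b}(\Omega_{w,b})$. We first prove the formula with $H$ in place of $K^{-1}$, and then show that $H=K^{-1}$.

\emph{Step 1.} Let $\Lambda$ be the set of edges in a large disc. Consider the finite graph formed by the vertices not covered by $\sigma\setminus\Lambda$ and the edges of $\Lambda$ between them. All its dimer coverings have the same sign, so its Kasteleyn matrix has an inverse $H_\Lambda$. Jacobi's formula for the minors of an inverse gives
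\begin{equation}\label{jacobi}
K^SH_\Lambda[S,(w,b)]=\frac{\sum_{\xi\supset S}[\xi:\sigma]}{\sum_{\sigma'}[\sigma':\sigma]} .
\end{equation}
The sums run over the $\xi\in\Omega_{w,b}$ and $\sigma'\in\Omega$ that agree with $\sigma$ outside $\Lambda$.

Let $F$ be a bounded function of the edges outside $\Lambda$. By \eqref{quasi}, the $\mu$-integral of $F$ times \eqref{jacobi} equals the $\nu_{w,b}$-integral of $F(\xi)1_{S\subset\xi}$ over those $\xi$ that agree outside $\Lambda$ with some dimer covering. On the other hand, the integrable function $g(\sigma)=\sum_{\bar\xi=\sigma,\ \xi\supset S}[\xi:\sigma]$ satisfies
\[
\mu(Fg)=\int F(\bar\xi)1_{S\subset\xi}\,d\nu_{w,b}.
\]
The two integrands coincide when $\gamma(\xi)\subset\Lambda$. So the $L^1(\mu)$ distance between \eqref{jacobi} and $\mu(g\mid\sigma\setminus\Lambda)$ is at most $2|\nu_{w,b}|(\gamma(\xi)\not\subset\Lambda)$, which tends to zero as $\Lambda$ grows. By backward martingale convergence and tail triviality, \eqref{jacobi} converges in $L^1$ to $\mu(g)=\nu_{w,b}(S\subset\xi)$.

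The case $S=\emptyset$ shows that $H_\Lambda\to H$ entrywise in probability. Hence $\nu_{w,b}(S\subset\xi)=K^SH[S,(w,b)]$. Passing to the limit in $\mu(S\subset\sigma\mid\sigma\setminus\Lambda)=K^SH_\Lambda[S]$ also gives
\begin{equation}\label{same}
H[S]=\mu(S\subset\sigma)/K^S=K^{-1}[S]
\end{equation}
for every finite matching $S$. For any other list of edges, both determinants vanish.

\emph{Step 2.} Fix a finite set $E_0$ of edges and indeterminates $V_e$, $e\in E_0$. For a list $T$ of pairs, define the polynomial
\[
Q_T=\sum_{S\subset E_0}H[S,T]\prod_{e\in S}V_e .
\]
Up to the factor $\prod_{e\in E_0}V_e$, this is the determinant of $[\delta_{ee'}/V_e+H(b_e,w_{e'})]_{e,e'\in E_0}$ bordered by the rows and columns of $T$. For edges $e_i=(w_i,b_i)$, the Desnanot--Jacobi identity therefore reads
\begin{equation}\label{DJ}
Q_{(w_1,b_2)}\,Q_{(w_2,b_1)}=Q_{e_1}Q_{e_2}-Q_\emptyset\, Q_{e_1,e_2}.
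\end{equation}
The same holds with $K^{-1}$ in place of $H$, and by \eqref{same} the right side is unchanged.

We show by induction on the graph distance between $w$ and $b$ that $Q_{(w,b)}$ is the same for both kernels, for every $E_0$. For neighbours this is \eqref{same}. Otherwise, write $(w,b)=(w_2,b_1)$, and let $b_2$ and $w_1$ be the neighbours of $w_2$ and $b_1$ on a geodesic joining them. The induction hypothesis applies to $(w_1,b_2)$.

Take a path from $w_1$ to $b_2$ as in Lemma~\ref{conn}, and enlarge $E_0$ to contain its even-numbered edges. The coefficient of the corresponding monomial in $Q_{(w_1,b_2)}$ is $\pm H[S']$, where $S'$ is the set of odd-numbered edges. It is nonzero by \eqref{same}. So $Q_{(w_1,b_2)}$ can be cancelled in \eqref{DJ}, and $Q_{(w_2,b_1)}$ is the same for both kernels. Setting variables to zero gives the claim for smaller $E_0$. The case $E_0=\emptyset$ says that $H=K^{-1}$.
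\end{proof}

\subsection{Invariance and mean growth rate}
Define a signed measure on states by
\[
m(\tau,e,d\xi)=a_\tau K(e)\,\nu_{w-\tau,b}(d\xi),\qquad e=(w,b).
\]
For nonnegative or $|m|$-integrable $U$,
\[
\int\sum_{\bar s=\sigma}|r(s)|\,U(s)\,\mu(d\sigma)=\int U\,d|m|.
\]
By \eqref{pivot} and \eqref{quasi}, each pivot maps $m$ to $-m$. Hence $\Phi$ preserves $|m|$.

Note that $e^{M|\m|}\le e^{2M\ell(\xi)}+e^{2M\ell(\xi')}$, and that $e'$ shares a vertex with $e$. From \eqref{tail}, the invariance of $|m|$ and the decay of $a_\tau$, we get
\begin{equation}\label{moment}
\sum_{\m\text{ at }e}r_\m\,\mu(\m\text{ enabled})\,e^{M|\m|}\le C_M\qquad\text{for all }M.
\end{equation}
So $L_\varphi F\in L^1(\mu)$ for local $F$, and the mean growth rate
\[
v_\f=\int\wind_\f(\overline{\Phi s}-\bar s)\,d|m|
\]
converges absolutely. Since $\Phi$ preserves $\tau$, we may treat each $\tau$ separately in the next two proofs.

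For a vertex $u$, let $\mathcal S_u$ be the set of states whose edge $e$ contains $u$. The white pivot exchanges the positive and the negative states of $\mathcal S_w$, and the black pivot does the same for $\mathcal S_b$. Therefore
\begin{equation}\label{parts}
\begin{aligned}
\int_{\mathcal S_w\cap\{r>0\}}(U\circ\Phi-U)\,d|m|&=-\int_{\mathcal S_w}U\,dm,\\
\int_{\mathcal S_b\cap\{r<0\}}(U\circ\Phi-U)\,d|m|&=\int_{\mathcal S_b}U\,dm.
\end{aligned}
\end{equation}
By Proposition~\ref{identity}, the $m$-mass of the states with edge $e=(w,b)$ is
\[
j(e)=a_\tau K(e)K^{-1}(b,w-\tau).
\]
Taking $U=1$ in \eqref{parts} shows that the periodic flow $j$ is divergence free.

\begin{prop}\label{inv}
For every local function $F$, we have $\mu(L_\varphi F)=0$.
\end{prop}

\begin{proof}
It is enough to consider $F=1_{S\subset\sigma}$. Let $u(e)$ be the $m$-integral of $F(\bar s)-\mu(F)$ over the states with edge $e$. By \eqref{parts},
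\[
\mu(L_\varphi F)=\lim_{R\to\infty}\Big(\sum_{b\in D_R}\sum_{e\ni b}u(e)-\sum_{w\in D_R}\sum_{e\ni w}u(e)\Big).
\]
All terms cancel, except those of the $O(R)$ edges with exactly one endpoint in $D_R$. For such an edge, \eqref{tail} allows us to replace $F(\bar\xi)$ by $F(\xi)$ with an error $O(e^{-R})$. Proposition~\ref{identity} then gives
\[
u(e)=a_\tau K(e)K^S\Big(K^{-1}[S,(w-\tau,b)]-K^{-1}[S]\,K^{-1}(b,w-\tau)\Big)+O(e^{-R}).
\]
After expanding the determinant, each remaining term contains a factor $K^{-1}(b,w_i)K^{-1}(b_k,w-\tau)$, where $w_i$ and $b_k$ are vertices of $S$. This factor is $O(R^{-2})$ by Theorem~\ref{KOS}(b), because the exponentials cancel up to a constant. The whole sum is $O(1/R)$.
\end{proof}

\begin{prop}\label{rate}
For every face $\f$, the rate $v_\f$ equals both expressions in \eqref{speed}.
\end{prop}

\begin{proof}
For each vertex $u$ choose a path $q_u$ from $u-\tau$ to $u$, in a periodic way, and regard it as a unit flow. The flow $\bar\xi-\xi$ runs from $w-\tau$ to $b$. So each state defines two finite cycles,
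\[
c^\WW(s)=\bar\xi-\xi-q_w-e,\qquad c^\BB(s)=\bar\xi-\xi-(e-\tau)-q_b,
\]
where $e-\tau$ denotes the translated edge. For a white pivot $s\mapsto s'$, we have $\xi'-\xi=e-e'$, and hence $\overline{s'}-\bar s=c^\WW(s')-c^\WW(s)$. For a black pivot, similarly, $\overline{s'}-\bar s=c^\BB(s')-c^\BB(s)$. The winding numbers of these cycles around $\f$ are $|m|$-integrable by \eqref{tail}. Summing \eqref{parts} over all vertices gives
\begin{equation}\label{par}
v_\f=\int\wind_\f(c^\BB-c^\WW)\,dm=\sum_{e=(w,b)}j(e)\wind_\f\big(q_w+e-q_b-(e-\tau)\big).
\end{equation}

Compute winding numbers as fluxes through the ray $\lambda$ obtained by concatenating the translates of $\lambda_\tau$ by $0,\tau,2\tau,\dots$. Since $\langle e,\lambda\rangle-\langle e-\tau,\lambda\rangle=\langle e,\lambda_\tau\rangle$, the winding number in \eqref{par} equals
\[
\langle e,\lambda_\tau\rangle+\beta(w)-\beta(b),\qquad\text{where }\beta(u)=\langle q_u,\lambda\rangle .
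\]
Both the winding number and $\langle e,\lambda_\tau\rangle$ vanish for all but finitely many $e$. So $\beta$ is constant outside a finite set, and this constant is zero because $\beta=0$ far from the ray. As $j$ is divergence free, the terms with $\beta$ sum to zero. Thus $v_\f=\langle j,\lambda_\tau\rangle$, which is the first expression in \eqref{speed}.

By \eqref{kernel}, the components of $\hom(j)$ are
\[
\hom(j)_k=a_\tau\int_{\T_B}z^\tau\operatorname{tr}\big(K(z)^{-1}z_k\partial_kK(z)\big)\,dz=a_\tau\int_{\T_B}z^\tau\,\frac{z_k\partial_kP}{P}\,dz .
\]
Orient $\T_B$ by the angles $(\arg z_1,\arg z_2)$. Then \eqref{flux} gives
\[
v_\f=\tau\wedge\hom(j)=-\frac{a_\tau}{4\pi^2}\int_{\T_B}d(z^\tau)\wedge\frac{dP}P .
\]
Remove small discs around the zeros of $P$ and apply Stokes' theorem. Near a zero, $dP/P$ is bounded by a constant over the distance to it, so in the limit
\[
v_\f=\frac{\mathrm i\,a_\tau}{2\pi}\sum_{z\in\T_B:\ P(z)=0}\operatorname{ind}(z)\,z^\tau ,
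\]
where $\operatorname{ind}(z)$ is the winding number of $P$ around $z$.

In a gaseous phase the sum is empty. At a node the index is zero, because the indices on the torus sum to zero, and also $\Im\zeta^\tau=0$. In the remaining case, the labelling in Theorem~\ref{KOS}(a) means that $\operatorname{ind}(\zeta)=-1$ and $\operatorname{ind}(\bar\zeta)=1$. Hence $v_\f=a_\tau\Im(\zeta^\tau)/\pi$. Summing over $\tau$ completes the proof.
\end{proof}

\subsection{End of the proof of Theorem~\ref{main}}
We approximate the dynamics by finite Markov chains $\eta^R$, which live on the restrictions of coverings to the edges in $D_R$. Start from the restriction of $\sigma_0$. When the clock of a move $\m$ with $D(\m)\cap D_R\ne\emptyset$ rings, draw a covering from $\mu$ conditioned on the current value of $\eta^R$. Perform $\m$ if it is enabled there, and restrict the result to $D_R$. If $D(\m)\subset D_R$, this is the original rule.

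By \eqref{moment}, moves are performed at finite total rate. The generator of $\eta^R$ is the conditional expectation of $L_\varphi F$ given the edges in $D_R$. By Proposition~\ref{inv}, the marginal of $\mu$ is invariant.

\begin{lem}\label{couple}
Consider two processes with the same $\sigma_0$ and the same clocks. Suppose that each is either a stationary solution or a chain $\eta^{R'}$ with $R'\ge2R$. The probability that they differ in $D_{R/2}$ before time $T$ is at most $C_TR^{-2}$.
\end{lem}

\begin{proof}
Counting paths shows that the moves of size at most $k$ whose discs meet a given disc of radius $Ck$ have total rate at most $C_1^k$. Take $k=\lfloor\kappa\log R\rfloor$, with $\kappa>0$ so small that $C_1^k\le R^{1/2}$.

Each process performs $\m$ at mean rate at most $r_\m\,\mu(\m\text{ enabled})$. By \eqref{moment}, the probability that one of them performs, before time $T$, a move of size greater than $k$ whose disc meets $D_R$ is at most $C_MTR^2e^{-Mk}$. For large $M$ this is $O(R^{-2})$. Suppose that no such move is performed.

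The first disagreement at an edge of $D_R$ is then caused by a move $\m$ of size at most $k$. Both processes apply the original rule to $\m$, so they already disagreed at some edge of $D(\m)$. Trace back in this way from a disagreement in $D_{R/2}$. We obtain $n=\lfloor cR/k\rfloor$ rings at decreasing times, belonging to moves of size at most $k$ whose consecutive discs intersect. The expected number of such sequences is at most $CR^2(C_1^kT)^n/n!$, which decays faster than any power of $R$.
\end{proof}

By the Borel--Cantelli lemma, the chains $\eta^{2^i}$ almost surely stabilize on every bounded region of space-time. The limit has law $\mu$ at each time. Every fixed move is treated by the original rule for large $i$, so the limit is a stationary solution.

Lemma~\ref{couple} also gives pathwise uniqueness. In particular, two independent choices of the auxiliary randomness lead to the same limit. The solution is therefore a translation covariant function of $\sigma_0$ and the clocks. Applying this to the process started at time $t$ gives the Markov property. This proves (i).

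By \eqref{moment} and Proposition~\ref{rate}, the process $J_\f$ has stationary integrable increments and $\mathbb EJ_\f(t)=vt$. By the ergodic theorem, $J_\f(t)/t$ converges almost surely and in $L^1$. The limit does not depend on $\f$, since $J_\f(t)-J_{\f'}(t)$ is bounded in $t$. It is therefore a translation invariant function of $\sigma_0$ and the clocks. Their joint law is ergodic under translations, so the limit equals $v$. This proves (ii).\qed

\subsection{Proof of Corollary~\ref{akpz}}
Let $u$ be a holomorphic coordinate on the spectral curve near $\zeta$, and put $y_k=\log z_k$. By Theorem~\ref{KOS}, the pair $(\Im y_1,\Im y_2)$ is an invertible affine function of $\rho$, and $y_1'/y_2'\notin\R$. So there is a unique $\alpha(u)\in\R^2$ with $\varphi'=\alpha(u)\cdot y'$.

Fix $u_0$ and put $g=\varphi-\alpha(u_0)\cdot y$. Then $g'(u_0)=0$, so the Hessian of $\pi v$ at this point is congruent to that of $\Im g$. The latter has determinant $-|g''(u_0)|^2$. The signature is therefore $(+,-)$ wherever $\varphi''-\alpha(u)\cdot y''\neq0$.

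Suppose that $g'$ has a zero of finite order $k$ at $u_0$. Then $\alpha(u)-\alpha(u_0)=O(|u-u_0|^k)$, and so
\[
\varphi''-\alpha(u)\cdot y''=g''(u)+O(|u-u_0|^k),
\]
which does not vanish in a punctured neighbourhood of $u_0$.

Otherwise $g$ is constant, and by analyticity $v$ is affine on $N^\circ\setminus\Z^2$. Let $B$ approach a boundary point of the component of the complement of the amoeba that corresponds to a vertex of $N$. Then $\rho$ tends to this vertex and $\zeta$ to a real point, so $v\to0$. An affine function vanishing at all vertices of $N$ is zero. This proves (i).

For (ii), one coordinate of $\zeta$ is not real, say $\zeta_1$. It is a local coordinate on the curve, so $v_0=\pi^{-1}\Im g(z_1)$ for some holomorphic $g$. Hermite interpolation at $\zeta_1$ and $\bar\zeta_1$, with conjugate data, gives a real polynomial $\varphi(z_1)$ that agrees with $g$ to order $k$.\qed

\appendix
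\section{Equivalence of dynamics on the honeycomb graph}
We prove Proposition~\ref{honey}. As in~\cite{CF}, place $\BB(x,n)$ at $(x,n)$ and $\WW(x,n)$ at $(x+\frac12,n-\frac12)$. The vertex $\BB(x,n)$ is joined to $\WW(x,n)$, $\WW(x-1,n+1)$ and $\WW(x,n+1)$ by edges of types I, II and III. Particles are dimers of type I. In the Borodin--Ferrari dynamics, a particle at $(x,n)$ jumps to the right at rate one, unless there is a particle at $(x+1,n-1)$. It pushes along the column of particles directly above it.

Here $K(e)=1$, $\tau=(-1,1)$ and $a_\tau=-1$, so $|r(s)|=1$ for all states. If the black hole is $\BB(x,n)$, then the white hole is $\WW(x,n)$, $\WW(x+1,n)$ or $\WW(x+1,n-1)$, according as $e$ has type II, III or I. A state of type II is thus a covering $\sigma$ with one particle $(x,n)$ lifted out. It has $r=-1$. We follow $\Phi$ from such a state until the next state of type II.

Call the edges $d_i=(\WW(x,i),\BB(x+1,i-1))$ \emph{rungs}. The first pivot is black and inserts $d_n$. If there is a particle at $(x+1,n-1)$, the next pivot removes $d_n$ again and leaves that particle lifted out. All three states have closure $\sigma$, and nothing moves.

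Otherwise, let $(x,n),\dots,(x,n+k-1)$ be the maximal column of particles, so that $d_{n+k}\in\sigma$. The holes successively occupy
\[
\{\BB(x,n),\WW(x+1,n)\},\quad\{\BB(x,n+1),\WW(x+1,n)\},\quad\{\BB(x,n+1),\WW(x+1,n+1)\},\ \dots
\]
until a pivot removes $d_{n+k}$. The resulting state has type II. Its closure $\sigma'$ is obtained from $\sigma$ by moving the $k$ particles to the right.

In each intermediate state, $d_n$ and $d_{n+k}$ are occupied and the rungs between them are empty. The rungs separate the two holes, and an augmenting path can pass from right to left only along an occupied rung. Give $\WW(y,i)$ the level $2i+y$ and $\BB(y,i)$ the level $2i+y+1$. Each vertex has exactly one neighbour one level higher, one at the same level, and one a level lower. It follows that the shortest augmenting path is one of the two paths that run along the sides of the column and turn at $d_n$ or at $d_{n+k}$.

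These two paths give the closures $\sigma$ and $\sigma'$. As the holes climb, the first becomes longer and the second shorter. So the closure changes exactly once, from $\sigma$ to $\sigma'$, and the state at which this happens contributes rate one to \eqref{gen}.

Conversely, start from a state of type I or III and run the pivots downwards. The holes descend until they meet an occupied rung, which almost surely exists. Hence every state lies on one of the segments just described, and \eqref{gen} is the Borodin--Ferrari generator.

Finally, $\lambda_\tau$ can be taken to cross a single edge, of type III, with sign $+1$. So \eqref{speed} reads
\[
v=-K^{-1}(\BB(x,n),\WW(x+1,n)),
\]
as in~\cite{CF}. The spectral curve is $1+z_1+z_2=0$. The measure with weights $a,b,c$ on the types II, I, III has $|\zeta_1|:|\zeta_2|:1=a:b:c$. The point $\varphi(\zeta)=-\zeta_2/\zeta_1=1+1/\zeta_1$ lies in the upper half plane, at distances $b/a$ from $0$ and $c/a$ from $1$. Its imaginary part is $(b/a)\sin\theta_c=\sin\theta_b\sin\theta_c/\sin\theta_a$, which gives \eqref{CF}.\qed

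\end{document}
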